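\documentclass[12pt,leqno]{article}

\usepackage{amssymb}
\usepackage{amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\supp}{\mathop{\rm supp}}
\newcommand{\sgn}{\mathop{\rm sgn}}
\newcommand{\tq}{\tilde q}
\newcommand{\tr}{\tilde r}
\newcommand{\eproof}{\hspace{.1in}\rule{.1in}{.1in}\par\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}

\begin{document}

\begin{center}
{\LARGE{On restriction and Strichartz estimates\\ with only two derivatives\\}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The aim of this paper is to determine how much smoothness is needed for the
Tomas--Stein restriction theorem and for the Strichartz estimates. Let $M\subset\R^d$ be a smooth
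hypersurface with nonvanishing Gaussian curvature and surface measure $\mu$, and let $K\subset M$ be
compact. By Tomas~\cite{Tom} and Stein, see~\cite{Stein},
\begin{equation}
\label{eq:TS}
\|\hat f\|_{L^2(K,\mu)}\les \|f\|_{L^p(\R^d)}\text{\ \ for\ \ }1\le p\le \frac{2(d+1)}{d+3}.
\end{equation}
The curvature hypothesis involves two derivatives of $M$, but the proof uses many more. Write $M$
locally as the graph of a function $\phi$ on $\R^n$, $n=d-1$. The starting point of the proof is the bound
\begin{equation}
\label{eq:decay}
\sup_{x}\Bigl|\int_{\R^n} e^{i(x\cdot\xi+t\phi(\xi))}\chi(\xi)^2\,d\xi\Bigr|\les |t|^{-\frac n2},
\end{equation}
where $\chi$ is a smooth cutoff. Bounds of this type also underlie the estimates of
Strichartz~\cite{Str}, the endpoint theorem of Keel and Tao~\cite{KT}, and the extensions
of~\eqref{eq:TS} by Greenleaf~\cite{Gre}, Mockenhaupt~\cite{Moc}, and Bak and Seeger~\cite{BS}.
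However, \eqref{eq:decay} is false for general $\phi\in C^k$ if $k<\frac{d+1}{2}$, see Section~\ref{sec:ex}.
The number of derivatives required by this approach therefore grows with the dimension, and the question is
whether~\eqref{eq:TS} itself requires them.

We show that it does not. The estimate~\eqref{eq:TS}, including the endpoint, holds for every $C^2$
hypersurface with nonvanishing Gaussian curvature, in every dimension and for any signs of the
principal curvatures. There is a corresponding statement for $C^2$ submanifolds of any codimension, see
Theorem~\ref{thm:TS}. Likewise, if $\nabla\phi$ is a bi-Lipschitz map of $\R^n$, then
\begin{equation}
\label{eq:str}
\|e^{it\phi(D)}f\|_{L^q_tL^r_x}\les\|f\|_{L^2}\text{\ \ provided\ \ }\frac2q+\frac nr=\frac n2,\quad q\ge2,\quad 2\le r<\infty.
\end{equation}
This includes the Keel--Tao endpoint $q=2$, and the inhomogeneous estimates hold as well. Both facts are
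consequences of Theorem~\ref{thm:main}, which also gives the optimal exponents when $\nabla\phi$ is merely
H\"older continuous. In Section~\ref{sec:res} we deduce a uniform resolvent estimate for $C^2$ symbols.

Several earlier results go in this direction. In the plane, restriction theorems are known for convex curves
of low regularity, see Sj\"olin~\cite{Sj} and Fraccaroli~\cite{Fra}. The decoupling theorems of Bourgain and
Demeter~\cite{BD1}, \cite{BD2} apply to $C^2$ hypersurfaces, but they lose a factor $R^\eps$ on balls of
radius $R$ and so do not reach the endpoint of~\eqref{eq:TS}. For averaging operators over hypersurfaces,
Schlag~\cite{Sch} proved the restricted weak-type endpoint bound with two derivatives, assuming a bound on the
number of intersection points of $d$ of the surfaces. Finally, Smith~\cite{Sm}, Tataru~\cite{Tat}, and
Koch and Tataru~\cite{KoT} obtained Strichartz estimates for symbols that have two derivatives in
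the {\em spatial} variable and are smooth in the frequency variable. To the best of our knowledge,
the endpoint of~\eqref{eq:TS} for general $C^2$ hypersurfaces in high dimensions, and~\eqref{eq:str} in the
generality above, have not appeared before.

From~\cite{Sm} and~\cite{Tat} we take the idea of mollifying the symbol so that the error is harmless on a given time
scale. From~\cite{KT} we take the dyadic decomposition in time and the atomic decomposition in space.
The difficulty here is that no single mollification is both accurate for long times and dispersive for short times. We
therefore mollify differently at every time scale, and we estimate the errors by means of the inequality
that is being proved. The unknown constant then reappears with a smaller exponent. Self-improving bounds
of this kind are a familiar device, see for example Section~3 of~\cite{Sch}. The last section contains the examples
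which show that~\eqref{eq:decay} fails and that our exponents cannot be improved.

\section{Strichartz estimates without dispersive decay}
\label{sec:main}

In order to treat submanifolds of higher codimension we let the time variable $t$ range over $\R^m$.
Nothing essential is lost by taking $m=1$ on a first reading. We write $\|F\|_{q,r}$ for the norm in
$L^q_t(\R^m;L^r_x(\R^n))$.

\begin{defi}
\label{def:class}
Let $\Omega\subset\R^n$ be open, $0<\alpha\le1$, and $0<\gamma\le n$. A $C^1$ map $\phi:\Omega\to\R^m$ is of
class $(\alpha,\gamma)$, with constant $A$, if
\begin{equation}
\label{eq:H1}
\|D\phi(\xi)-D\phi(\xi')\|\le A|\xi-\xi'|^\alpha\text{\ \ for all\ \ }\xi,\xi'\in\Omega
\end{equation}
and if
\begin{equation}
\label{eq:H2}
\bigl|\{\xi\in\Omega\:|\:|\nabla(\omega\cdot\phi)(\xi)-v|\le\rho\}\bigr|\le A\rho^\gamma
\end{equation}
for all unit vectors $\omega\in\R^m$, all $v\in\R^n$, and all $\rho>0$. We set
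$\sigma=\frac{\alpha\gamma}{1+\alpha}$, and we call a pair $(q,r)$ admissible if
\begin{equation}
\label{eq:adm}
\frac mq=\sigma\Bigl(\frac12-\frac1r\Bigr),\qquad q\ge2,\qquad 2<r<\infty.
\end{equation}
\end{defi}

\noindent Condition~\eqref{eq:H2} says that the group velocity does not concentrate. Nondegeneracy conditions of
this kind are standard in the theory of velocity averages, see~\cite{GLPS}. If $m=1$ and $\nabla\phi$ is bi-Lipschitz, then
$\phi$ is of class $(1,n)$ and $\sigma=\frac n2$.

Fix $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$, and fix $0<d_0\le1$ such that the $d_0$-neighborhood of
$\supp\chi$ lies in $\Omega$. Let
\[ U(t)=\chi(D)\,e^{it\cdot\phi(D)},\qquad t\in\R^m, \]
be the Fourier multiplier operator with symbol $\chi(\xi)e^{it\cdot\phi(\xi)}$.

\begin{theorem}
\label{thm:main}
Let $\phi$ be of class $(\alpha,\gamma)$, and let $(q,r)$ and $(\tq,\tr)$ be admissible. Then
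\begin{equation}
\label{eq:hom}
\|U(t)f\|_{q,r}\le C\|f\|_{L^2(\R^n)}.
\end{equation}
If $m=1$, then also
\begin{equation}
\label{eq:ret}
\Bigl\|\int_{s<t}U(t)U(s)^*F(s)\,ds\Bigr\|_{q,r}\le C\|F\|_{\tq',\tr'}.
\end{equation}
The constant depends only on $n,m,\alpha,\gamma,A,\chi,d_0$ and the exponents.
\end{theorem}

\noindent Implicit constants in this section depend only on the same quantities. Here is the idea of the proof.
For times of size $\tau$ one can replace $\phi$ by any function which differs from it by $\theta/\tau$, at
the price of a relative error $\theta$. Such a function can be chosen to be dispersive at time $\tau$, with a
constant that is a negative power of $\theta$. A fixed $\theta$ would produce a logarithmic divergence on
summing over dyadic $\tau$. But for functions whose supports have a given measure, only a few values of $\tau$ are
critical. For long times there is room in the dispersive bound, and we use it to make $\theta$ small. For short
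times conservation of mass suffices. Lemma~\ref{lem:moll} below constructs the approximation,
Lemma~\ref{lem:pair} controls the error, and Lemma~\ref{lem:sum} carries out the summation.

\begin{lemma}
\label{lem:moll}
For every $\tau>0$ and $0<\theta\le1$ there is a continuous map $\phi^*:\supp\chi\to\R^m$ such that
$|\phi^*-\phi|\les\theta/\tau$ on $\supp\chi$ and
\begin{equation}
\label{eq:disp}
\Bigl|\int e^{i(x\cdot\xi+t\cdot\phi^*(\xi))}\chi(\xi)^2\,d\xi\Bigr|\les\theta^{-n}\tau^{-\sigma}
\end{equation}
for all $x\in\R^n$ and $\tau\le|t|\le4\sqrt m\,\tau$.
\end{lemma}
\noindent
\underline{Proof:} Define $\delta$ by $\delta^{1+\alpha}=\theta/\tau$. If $\delta>d_0/4$, then $\tau\les1$. In that
case we take $\phi^*=\phi$ and bound the integral by $|\supp\chi|\les\tau^{-\sigma}$.

Now let $\delta\le d_0/4$. Choose an even, nonnegative $\eta\in C_c^\infty(B(0,1))$ with integral one, and set
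$\eta_\delta=\delta^{-n}\eta(\cdot/\delta)$ and $\phi^*=\phi\ast\eta_\delta$. This is defined on the
$2\delta$-neighborhood of $\supp\chi$, and there
\begin{equation}
\label{eq:mollbd}
|\phi^*-\phi|\les\delta^{1+\alpha},\qquad \|D\phi^*-D\phi\|\les\delta^\alpha,\qquad
|\partial^\beta\phi^*|\le C_\beta\,\delta^{1+\alpha-|\beta|}\text{\ \ if\ \ }|\beta|\ge2.
\end{equation}
All three bounds follow from~\eqref{eq:H1}. The first uses in addition that $\eta$ is even, and the last that
the derivatives of $\eta$ have integral zero.

Insert $1=\int\eta_\delta(\xi-\xi_0)\,d\xi_0$ into~\eqref{eq:disp} and substitute $\xi=\xi_0+\delta y$. The left-hand side
is then at most
\[
\int\Bigl|\int e^{i\delta y\cdot(x+\nabla(t\cdot\phi)(\xi_0))}\,e^{iR(y)}\chi(\xi_0+\delta y)^2\,\eta(y)\,dy\Bigr|\,d\xi_0,
\]
where $\xi_0$ ranges over the $\delta$-neighborhood of $\supp\chi$ and
\[ R(y)=t\cdot\bigl[\phi^*(\xi_0+\delta y)-\phi^*(\xi_0)-\delta\,D\phi(\xi_0)y\bigr]. \]
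By~\eqref{eq:mollbd}, the derivatives of $R$ of orders $1,\ldots,n+1$ are $\les\tau\delta^{1+\alpha}\le1$ on $|y|\le1$.
Write $t=|t|\omega$ and $v=-x/|t|$. Integration by parts bounds the inner integral by a constant times
\[ \bigl(1+\delta\tau\,|\nabla(\omega\cdot\phi)(\xi_0)-v|\bigr)^{-n-1}. \]
In view of~\eqref{eq:H2} and $\gamma\le n$, the integral of this expression over $\xi_0\in\Omega$ is
\[ \les\sum_{i\ge0}2^{-i(n+1)}\Bigl(\frac{2^i}{\delta\tau}\Bigr)^{\gamma}\les(\delta\tau)^{-\gamma}
=\theta^{-\frac{\gamma}{1+\alpha}}\,\tau^{-\sigma}\le\theta^{-n}\tau^{-\sigma}, \]
as claimed. \eproof

\noindent Set
\[ TF=\int_{\R^m}U(s)^*F(s)\,ds. \]
Fix a large cube $Q\subset\R^m$. Until the end of the proof of Lemma~\ref{lem:sum}, the functions $F$ and $G$ are bounded,
compactly supported, and vanish for $t\notin Q$, and $B\ge1$ is a number such that
\begin{equation}
\label{eq:apriori}
\|TF\|_2\le B\|F\|_{\tq',\tr'},\qquad \|TG\|_2\le B\|G\|_{q',r'}
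\end{equation}
for all such functions. A finite $B$, possibly depending on $Q$, exists. Indeed, $\chi$ has compact support, so $U(s)^*$ maps
$L^{r'}$ and $L^{\tr'}$ to $L^2$ uniformly in $s$ by the Hausdorff--Young inequality, and one can apply
H\"older's inequality on $Q$. No implicit constant below depends on $Q$ or $B$.

For half-open dyadic cubes $I,J\subset\R^m$ of the same side-length $\tau$, write $I\sim J$ if their closures are disjoint
but the closures of their parents are not. The sets $I\times J$ with $I\sim J$ partition $\{(s,t)\:|\:s\not=t\}$.
Every $I$ is related to at most $6^m$ cubes $J$, and
\[ \tau\le|t-s|\le4\sqrt m\,\tau\text{\ \ on\ \ }I\times J. \]

\begin{lemma}
\label{lem:pair}
Let $I\sim J$ have side-length $\tau$. Suppose that $F(s)=0$ for $s\notin I$ and $G(t)=0$ for $t\notin J$. Then for
every $0<\theta\le1$,
\[
|\la TF,TG\ra|\les\theta^{-n}\tau^{-\sigma}\|F\|_{1,1}\|G\|_{1,1}+\theta B^2\|F\|_{\tq',\tr'}\|G\|_{q',r'}.
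\]
\end{lemma}
\noindent
\underline{Proof:} One has
\[ \la TF,TG\ra=\iint\bigl\la\chi(D)^2e^{i(t-s)\cdot\phi(D)}F(s),G(t)\bigr\ra\,ds\,dt. \]
Let $\Lambda$ be the same integral with $\phi$ replaced by the map $\phi^*$ from Lemma~\ref{lem:moll}.
By~\eqref{eq:disp},
\[ |\Lambda|\les\theta^{-n}\tau^{-\sigma}\|F\|_{1,1}\|G\|_{1,1}. \]
To compare the two integrals, let $\psi=\phi^*-\phi$ on $\supp\chi$ and $\psi=0$ elsewhere, and pick $t_0\in I$. Then
\[
e^{i(t-s)\cdot\psi}-1=\sum_{|\beta|+|\nu|\ge1}\frac{i^{|\beta|}(-i)^{|\nu|}}{\beta!\,\nu!}\,
(t-t_0)^\beta(s-t_0)^\nu\,\psi^{\beta+\nu},
\]
where $\beta,\nu$ are multi-indices of length $m$. The series converges uniformly for $s\in I$, $t\in J$, and $\xi\in\R^n$. Hence
\[
\Lambda-\la TF,TG\ra=\sum_{|\beta|+|\nu|\ge1}\frac{i^{|\beta|}(-i)^{|\nu|}}{\beta!\,\nu!}\,
\bigl\la\psi^{\beta+\nu}(D)\,T[(s-t_0)^\nu F],\;T[(t-t_0)^\beta G]\bigr\ra.
\]
Here $|s-t_0|\les\tau$, $|t-t_0|\les\tau$, and $|\psi|\les\theta/\tau$. The multiplier $\psi^{\beta+\nu}(D)$ acts on $L^2$, so
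that no smoothness of $\psi$ is needed. By Plancherel and~\eqref{eq:apriori}, each inner product is
at most
\[ (C\theta)^{|\beta|+|\nu|}B^2\|F\|_{\tq',\tr'}\|G\|_{q',r'}. \]
The lemma follows since
\[ \sum_{|\beta|+|\nu|\ge1}\frac{(C\theta)^{|\beta|+|\nu|}}{\beta!\,\nu!}=e^{2mC\theta}-1\les\theta. \]
\eproof

\noindent The next lemma is the heart of the proof. Its point is that the exponent of $B$ is less than two.
By a step function we mean a finite linear combination of indicator functions of bounded boxes in
$\R^m\times\R^n$. We write $F_I(t,x)=1_I(t)F(t,x)$.

\begin{lemma}
\label{lem:sum}
Let $\kappa=\frac1{n+1}$. For all step functions $F,G$ which vanish for $t\notin Q$,
\begin{equation}
\label{eq:sum}
\sum_{I\sim J}|\la TF_I,TG_J\ra|\les B^{2-2\kappa}\,\|F\|_{\tq',\tr'}\|G\|_{q',r'}.
\end{equation}
\end{lemma}
\noindent
\underline{Proof:} We use the atomic decomposition of~\cite{KT}. For $l\in\Z$, let $h_l(t)$ be the value at $2^l$ of
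the nonincreasing rearrangement of $|G(t,\cdot)|$, and put
\[ G_l=G\,1_{\{h_{l+1}(t)<|G(t,x)|\le h_l(t)\}},\qquad d_l(t)=2^{l/r'}h_l(t). \]
Then $G=\sum_lG_l$ almost everywhere, and the sum is finite. The function $G_l(t,\cdot)$ is bounded by $2^{-l/r'}d_l(t)$ and
vanishes outside a set of measure at most $2^{l+1}$. Moreover,
\[ \sum_ld_l(t)^{r'}\le2\|G(t)\|_{r'}^{r'}. \]
Since $q'\le2$ and $r'\le2$, Minkowski's inequality yields
\begin{equation}
\label{eq:atoms}
\Bigl(\sum_l\|d_l\|_{q'}^2\Bigr)^{\frac12}\le\Bigl\|\Bigl(\sum_ld_l^2\Bigr)^{\frac12}\Bigr\|_{q'}\les\|G\|_{q',r'}.
\end{equation}
Decompose $F=\sum_kF_k$ in the same way with respect to $(\tq,\tr)$, and denote its coefficients by $c_k(t)$.

Now fix $k,l$ and a pair $I\sim J$ of side-length $\tau=2^j$. Set
\[ a=\|c_k\|_{L^{\tq'}(I)},\qquad b=\|d_l\|_{L^{q'}(J)},\qquad u=k-\sigma j,\qquad w=l-\sigma j. \]
For $1\le p\le2$ one has $\|G_l(t)\|_p\les2^{l(\frac1p-\frac1{r'})}d_l(t)$. H\"older's inequality on $J$ costs a factor
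$\tau^{m/q}=2^{\sigma j(\frac12-\frac1r)}$, see~\eqref{eq:adm}. Therefore $G_{l,J}:=(G_l)_J$ satisfies
\begin{equation}
\label{eq:norms}
\|G_{l,J}\|_{q',r'}\les b,\qquad \|G_{l,J}\|_{1,2}\les2^{-(\frac12-\frac1r)w}\,b,\qquad
\tau^{-\frac\sigma2}\|G_{l,J}\|_{1,1}\les2^{\frac wr}\,b.
\end{equation}
The same holds for $F_{k,I}$ with $\tq,\tr,u,a$ in place of $q,r,w,b$. We estimate
\[ X=|\la TF_{k,I},TG_{l,J}\ra| \]
in three ways. The first two use Cauchy--Schwarz, the trivial bound $\|TF\|_2\le\|F\|_{1,2}$ for one factor,
and~\eqref{eq:apriori} for the other. They give
\begin{equation}
\label{eq:two}
X\les B\,2^{-(\frac12-\frac1{\tr})u}\,ab,\qquad X\les B\,2^{-(\frac12-\frac1r)w}\,ab.
\end{equation}
For the third, let $Y=2^{\frac u{\tr}+\frac wr}$. By Lemma~\ref{lem:pair} and~\eqref{eq:norms},
\[ X\les(\theta^{-n}Y+\theta B^2)\,ab\text{\ \ for all\ \ }0<\theta\le1. \]
If $Y\le B^2$, then the choice $\theta=(Y/B^2)^\kappa$ leads to
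\begin{equation}
\label{eq:three}
X\les B^{2-2\kappa}\,Y^\kappa\,ab.
\end{equation}
If $Y>B^2$, then~\eqref{eq:three} follows from $X\les B^2ab$, which is immediate from~\eqref{eq:apriori}.

Note that $B\le B^{2-2\kappa}$ because $\kappa\le\frac12$. Thus~\eqref{eq:two} and~\eqref{eq:three} combine to
$X\les B^{2-2\kappa}2^{\ell(u,w)}ab$, where
\[
\ell(u,w)=\min\Bigl\{-\Bigl(\frac12-\frac1{\tr}\Bigr)u,\;-\Bigl(\frac12-\frac1r\Bigr)w,\;\kappa\Bigl(\frac u{\tr}+\frac wr\Bigr)\Bigr\}.
\]
If $u>0$ or $w>0$, then one of the first two entries is negative. Otherwise the third one is negative, unless $u=w=0$.
This is where $2<r,\tr<\infty$ is used. Since $\ell$ is continuous and homogeneous of degree one, there is
$\eps>0$ such that $\ell(u,w)\le-\eps(|u|+|w|)$.

It remains to sum. For fixed $j,k,l$, Cauchy--Schwarz and $q',\tq'\le2$ imply
\[
\sum_{I\sim J,\;|I|=2^{jm}}\|c_k\|_{L^{\tq'}(I)}\|d_l\|_{L^{q'}(J)}\le6^m\|c_k\|_{\tq'}\|d_l\|_{q'}.
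\]
Furthermore,
\[ \sum_{j\in\Z}2^{-\eps(|k-\sigma j|+|l-\sigma j|)}\les2^{-\frac\eps2|k-l|}. \]
The left-hand side of~\eqref{eq:sum} is consequently
\[ \les B^{2-2\kappa}\sum_{k,l}2^{-\frac\eps2|k-l|}\,\|c_k\|_{\tq'}\|d_l\|_{q'}. \]
Young's inequality on $\Z$ and~\eqref{eq:atoms} finish the proof. \eproof

\noindent
\underline{Proof of Theorem~\ref{thm:main}:} First take $(\tq,\tr)=(q,r)$, and let $B$ be the smallest number $\ge1$ for
which~\eqref{eq:apriori} holds. For a step function $F$ the integrand in
\[ \|TF\|_2^2=\iint\la U(s)^*F(s),U(t)^*F(t)\ra\,ds\,dt \]
is bounded and compactly supported. We may therefore split the integral into the sets $I\times J$, and
Lemma~\ref{lem:sum} gives
\[ \|TF\|_2^2\le CB^{2-2\kappa}\|F\|_{q',r'}^2. \]
Step functions are dense, so $B^2\le\max(1,CB^{2-2\kappa})$. As $B$ is finite, it follows that $B\les1$ uniformly in~$Q$.
This is the dual form of~\eqref{eq:hom}.

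We now know that~\eqref{eq:apriori} holds with $B\les1$ for any two admissible pairs. If $m=1$, then the region $s<t$ is
the union of some of the rectangles $I\times J$. Hence
\[ \Bigl|\iint_{s<t}\la U(t)U(s)^*F(s),G(t)\ra\,ds\,dt\Bigr|\le\sum_{I\sim J}|\la TF_I,TG_J\ra|, \]
and~\eqref{eq:ret} follows from Lemma~\ref{lem:sum} by duality. \eproof

\noindent In the case $(\alpha,\gamma)=(1,n)$ the cutoff $\chi$ can be removed.

\begin{cor}
\label{cor:schr}
Let $\phi:\R^n\to\R$ be of class $(1,n)$; for instance, let $\nabla\phi$ be bi-Lipschitz. Then~\eqref{eq:str} holds.
Moreover, \eqref{eq:ret} holds with $U(t)=e^{it\phi(D)}$ for all admissible pairs.
\end{cor}
\noindent
\underline{Proof:} The case $r=2$ of~\eqref{eq:str} is Plancherel's theorem. For the others, fix $\chi$ with $\chi(0)=1$ and
take $d_0=1$. For $R>0$ the function $R^{-2}\phi(R\xi)$ is of class $(1,n)$ with the same constant as $\phi$. Apply
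Theorem~\ref{thm:main} to it and rescale. Since $\sigma=\frac n2$, this gives~\eqref{eq:hom} and~\eqref{eq:ret} for
$\chi(D/R)e^{it\phi(D)}$ with constants independent of $R$. Now let $R\to\infty$ and use Fatou's lemma. \eproof

\section{The Tomas--Stein theorem for $C^2$ submanifolds}
\label{sec:TS}

We now return to~\eqref{eq:TS}. All that is needed is to pass from curvature to Definition~\ref{def:class}.

\begin{lemma}
\label{lem:rank}
Let $\phi$ be a $C^2$ map from a neighborhood of $\xi_0\in\R^n$ to $\R^m$. Suppose that the Hessian
$H_\omega=D^2(\omega\cdot\phi)(\xi_0)$ has rank at least $k\ge1$ for every unit vector $\omega$. Then $\phi$ is of
class $(1,k)$ on some ball $\Omega$ centered at $\xi_0$. The same ball and the same constant work for all maps
which are sufficiently close to $\phi$ in $C^2(\Omega)$.
\end{lemma}
\noindent
\underline{Proof:} By compactness, the $k$-th largest singular value of $H_\omega$ is at least $2c$ for some $c>0$ and all $\omega$.
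Hence there are $k$-dimensional subspaces $V_\omega$ such that $|H_\omega y|\ge2c|y|$ for $y\in V_\omega$. Choose $\Omega$ so small that
$\|D^2(\omega\cdot\phi)-H_\omega\|\le c/2$ on $\Omega$ for all $\omega$. Let $\psi$ be any $C^2$ map
with $\|D^2(\omega\cdot\psi)-H_\omega\|\le c$ on $\Omega$ for all $\omega$. Then $\psi$ satisfies~\eqref{eq:H1} with $\alpha=1$, and
\[ |\nabla(\omega\cdot\psi)(\xi)-\nabla(\omega\cdot\psi)(\xi')|\ge c|\xi-\xi'|\text{\ \ whenever\ \ }\xi-\xi'\in V_\omega. \]
Thus the set in~\eqref{eq:H2} meets each translate of $V_\omega$ in a set of diameter at most $2\rho/c$. By Fubini's
theorem its measure is $\les\rho^k$. \eproof

\begin{theorem}
\label{thm:TS}
Let $M\subset\R^{n+m}$ be a $C^2$ submanifold of dimension $n$ with surface measure $\mu$. Suppose that at every point, and
in every normal direction, the second fundamental form of $M$ has rank at least $k\ge1$. Then for every compact $K\subset M$,
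\begin{equation}
\label{eq:TSk}
\|\hat f\|_{L^2(K,\mu)}\le C\|f\|_{L^p(\R^{n+m})}\text{\ \ provided\ \ }p'\ge2+\frac{4m}k.
\end{equation}
In particular, \eqref{eq:TS} holds for every $C^2$ hypersurface with nonvanishing Gaussian curvature.
\end{theorem}
\noindent
\underline{Proof:} The statement is local. Near a given point, and after a rigid motion, $M$ is the graph of a $C^2$ map $\phi$
with $D\phi(0)=0$. The matrices $D^2(\omega\cdot\phi)(0)$ are the second fundamental forms at this point, so $\phi$ is of class $(1,k)$
on a ball $\Omega$ by Lemma~\ref{lem:rank}. Thus $\sigma=\frac k2$, and $q=r=2+\frac{4m}k$ is admissible. Let
$\Omega'$ be a smaller concentric ball, and take $\chi=1$ on $\Omega'$. Then~\eqref{eq:hom} states that
\[
\Bigl\|\int_{\Omega'}e^{i(x\cdot\xi+t\cdot\phi(\xi))}g(\xi)\,d\xi\Bigr\|_{L^q(\R^{n+m})}\les\|g\|_{L^2(\Omega')}.
\]
Since $\mu$ is comparable to $d\xi$, this is dual to~\eqref{eq:TSk} with $p'=q$. The remaining exponents follow by
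interpolation with $p=1$. For the last statement take $m=1$ and $k=n$. \eproof

\noindent For smooth hypersurfaces, \eqref{eq:TSk} is due to Greenleaf~\cite{Gre}. Taking $k=n-1$ in Lemma~\ref{lem:rank} also gives
the Strichartz estimates for wave equations associated with $C^2$ norms.

\begin{cor}
\label{cor:wave}
Let $n\ge2$, and let $\phi\in C^2(\R^n\setminus\{0\})$ be real and positively homogeneous of degree one, with a Hessian of
rank $n-1$ everywhere. If $\frac1q=\frac{n-1}2(\frac12-\frac1r)$, $q\ge2$, and $2<r<\infty$, then
\[ \|e^{it\phi(D)}f\|_{q,r}\les\|f\|_{\dot H^s(\R^n)},\qquad s=\frac n2-\frac nr-\frac1q. \]
\end{cor}
\noindent
\underline{Proof:} If $\hat f$ is supported in $\frac12\le|\xi|\le2$, then this follows from Lemma~\ref{lem:rank},
Theorem~\ref{thm:main}, and a finite partition of unity. Other dyadic annuli are obtained by scaling. The pieces are summed by
means of the Littlewood--Paley inequality and Minkowski's inequality, using $q,r\ge2$ and $r<\infty$. \eproof

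\section{A uniform resolvent estimate}
\label{sec:res}

Kenig, Ruiz, and Sogge~\cite{KRS} deduced uniform bounds for the resolvent of the Laplacian from restriction estimates. The following
is a version for $C^2$ symbols, localized in frequency. We will use the lemma of Christ and Kiselev~\cite{CK} in the following form.
Let $\mathcal K(t,s)$ be a bounded, strongly continuous family of operators from a Banach space $X$ to a Banach space $Y$, and suppose that
$F\mapsto\int\mathcal K(t,s)F(s)\,ds$ maps $L^a(\R;X)$ to $L^b(\R;Y)$ with norm $N$, where $1\le a<b\le\infty$. Then the operator obtained by
restricting the integral to $s<t$ has norm at most $C_{a,b}N$.

\begin{theorem}
\label{thm:res}
Let $P$ be a real $C^2$ function without critical points on an open set $O\subset\R^d$. Suppose that its level sets have at least
$k\ge1$ nonzero principal curvatures at every point. Let $\zeta\in C_c^\infty(O)$ and $q=2+\frac4k$. Then
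\[ \|\zeta(D)(P(D)-z)^{-1}F\|_{L^q(\R^d)}\le C\|F\|_{L^{q'}(\R^d)} \]
with a constant that is independent of $z\in{\mathbb C}\setminus\R$.
\end{theorem}
\noindent
\underline{Proof:} We may assume that $\zeta$ is real. By taking adjoints we may also assume that $z=\lambda+i\eps$ with $\eps>0$.
Observe that a bounded multiplier which is supported in a fixed compact set maps $L^{q'}$ to $L^q$, by the Hausdorff--Young inequality.
Such multipliers can be discarded.

Write the frequency variable as $(\xi,\eta)\in\R^n\times\R$, where $n=d-1$, and the dual variable as $(x,t)$. After a partition of unity and a
rotation, we are in the following situation. There are a ball $\Omega$ and open intervals $Y$ and $L$ such that $\partial_\eta P\sim1$ on $\Omega\times Y$, the
function $\zeta$ is supported in $\Omega\times Y$, and $P(\supp\zeta)\subset L$. For $\lambda\in L$, the set $\{P=\lambda\}\cap(\Omega\times Y)$ is the graph of a
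function $\phi_\lambda$ on $\Omega$. By the implicit function theorem, $\phi_\lambda(\xi)$ is $C^2$ in $(\lambda,\xi)$. By Lemma~\ref{lem:rank} we can
therefore arrange that all the $\phi_\lambda$ are of class $(1,k)$ with the same constant. If $\lambda\notin L$, then $\zeta/(P-z)$ is uniformly bounded,
so let $\lambda\in L$. Set
\[ y=\eta-\phi_\lambda(\xi),\qquad e(\xi)=\partial_\eta P(\xi,\phi_\lambda(\xi)),\qquad \zeta_0(\xi)=\zeta(\xi,\phi_\lambda(\xi)). \]
On $\Omega\times Y$ one has $e\sim1$, $|P-\lambda|\sim|y|$, $P-\lambda=ey+O(y^2)$, and $\zeta=\zeta_0+O(|y|)$.
If $\eta\notin Y$ and $\zeta_0(\xi)\not=0$, then $|y|\gtrsim1$. Hence, for a fixed $\beta\in C_c^\infty(\R)$ with $\beta=1$ on $Y$, the difference
\[ \frac{\zeta(\xi,\eta)}{P(\xi,\eta)-z}-\frac{\zeta_0(\xi)\beta(\eta)}{e(\xi)y-i\eps} \]
is bounded uniformly in $z$ and can be discarded. Since $\beta(D_t)$ is bounded on $L^q$, it remains to consider
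\[
\frac{\zeta_0}{ey-i\eps}=\frac{i\zeta_0}{e}\int_0^\infty\exp\bigl(-it\eta+it\phi_\lambda-\eps t/e\bigr)\,dt.
\]
For $t>0$,
\[ \exp(-\eps t/e)=\frac1\pi\int_\R\exp(i\nu t)\,\frac{\eps/e}{\nu^2+(\eps/e)^2}\,d\nu, \]
and the density is $\les\eps/(\nu^2+\eps^2)$ uniformly in $\xi$. Let $U(t)=\chi(D)e^{it\phi_\lambda(D)}$, where $\chi=1$ on the projection of
$\supp\zeta$ to $\Omega$. Our operator is then an average, with respect to the probability measure $\frac{\eps\,d\nu}{\pi(\nu^2+\eps^2)}$, of operators
\[ F\mapsto e^{i\nu t}\int_{s<t}U(t)\,a_\nu(D)\,U(s)^*\bigl[e^{-i\nu s}F(s)\bigr]\,ds \]
with $|a_\nu(\xi)|\les1$. Without the restriction $s<t$, these map $L^{q'}(\R^d)$ to $L^q(\R^d)$ uniformly, by~\eqref{eq:hom}, its dual, and
Plancherel's theorem. Since $q'<q$, the Christ--Kiselev lemma allows us to impose that restriction, and we are done. \eproof

\section{The failure of decay and the sharpness of the exponents}
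\label{sec:ex}

In this section $m=1$. We first show that the preceding results cannot be obtained from~\eqref{eq:decay}.

\begin{lemma}
\label{lem:nodecay}
Let $k\ge2$, and let $H$ be a nondegenerate quadratic form on $\R^n$. There are a function $\phi\in C^k$ on a ball $\Omega$, whose Hessian
is everywhere nondegenerate with the same signature as $H$, and a cutoff $\chi\in C_c^\infty(\Omega)$, such that
\[ \Bigl|\int e^{it\phi(\xi)}\chi(\xi)^2\,d\xi\Bigr|\gtrsim\frac{t^{1-k}}{(\log t)^2} \]
for $t=2^j$ and all large $j$. In particular, \eqref{eq:decay} fails if $k<\frac n2+1$.
\end{lemma}
\noindent
\underline{Proof:} Let $\Omega$ be a ball whose closure does not contain the origin, and take a nonzero $\chi\in C_c^\infty(\Omega)$ with $\chi\ge0$.
Since $H$ is a submersion on $\Omega$, it pushes $\chi^2\,d\xi$ forward to $w(y)\,dy$ with $w\in C_c^\infty(\R)$. After multiplying $\chi$ by a positive
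smooth function of $H$, we may assume that $w$ equals a constant $w_0>0$ on some open interval $J$. Choose a nonzero $\beta\in C_c^\infty(J)$ with $\beta\ge0$, and set
\[ \Theta(y)=\beta(y)\sum_{i\ge1}i^{-2}\,2^{-ik}\cos(2^iy),\qquad h(y)=y+c\,\Theta(y). \]
Then $\Theta\in C^k$. For small $c>0$, the map $h$ is a $C^k$ diffeomorphism of $\R$ which preserves $J$ and is the identity outside $J$. The function
$\phi=h^{-1}\circ H$ tends to $H$ in $C^2(\Omega)$ as $c\to0$, which gives the assertion about the Hessian. Changing variables,
\[ \int e^{it\phi}\chi^2\,d\xi=\int e^{ity}w(h(y))h'(y)\,dy=\int e^{ity}\bigl(w(y)+cw_0\Theta'(y)\bigr)\,dy. \]
Both $\hat w$ and $\hat\beta$ decay rapidly, and $|2^j-2^i|\ge2^{j-1}$ for $i\not=j$. At $t=2^j$, the modulus of the last integral is therefore
\[ \frac12\,c\,w_0\,\hat\beta(0)\,j^{-2}\,2^{j(1-k)}+O(2^{-jN}) \]
for every $N$. \eproof

\noindent The remaining examples rest on Knapp's argument, which we recall. Suppose that~\eqref{eq:hom} holds for some pair $(q,r)$, admissible or not.
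Suppose also that $\chi=1$ on a box of volume $V$, and that $\phi$ differs from an affine function by at most $\eps$ on this box.
Let $\hat f$ be the indicator function of the box. If $|t|\le c/\eps$ with $c$ small, then $|U(t)f|\gtrsim V$ on a set of measure $\gtrsim V^{-1}$. Consequently,
\begin{equation}
\label{eq:knapp}
\eps^{-\frac1q}\,V^{\frac12-\frac1r}\les1.
\end{equation}

\noindent\underline{Remark:} It follows that a $C^2$ hypersurface satisfies~\eqref{eq:TS} on all compact subsets {\em if and only if} its
Gaussian curvature does not vanish. For smooth hypersurfaces the necessity was noted by Iosevich and Lu~\cite{IL}. To see it here, suppose that the
quadratic Taylor polynomial of $\phi$ at the origin has no second order terms involving $\xi_1$. Fix a large $R$, and consider a box of dimensions
$R\rho\times\rho\times\ldots\times\rho$ centered at the origin. For small $\rho$ one can take $\eps=C\rho^2$ with $C$ independent of $R$.
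If $q=r=2+\frac4n$, then~\eqref{eq:knapp} becomes $R^{\frac12-\frac1r}\les1$, which is false for large $R$.

\medskip\noindent Finally, the value of $\sigma$ in Theorem~\ref{thm:main} is optimal for all $\alpha$ and $\gamma$. In particular, the Lipschitz
condition on $\nabla\phi$ in Corollary~\ref{cor:schr} cannot be relaxed to a local H\"older condition.

\begin{lemma}
\label{lem:sharp}
Let $0<\alpha\le1$ and $0<\gamma\le n$. There is a function $\phi$ of class $(\alpha,\gamma)$ on $(-2,2)^n$ with the following property.
If $\chi=1$ near the origin and~\eqref{eq:hom} holds, then $\frac1q\le\sigma(\frac12-\frac1r)$.
\end{lemma}
\noindent
\underline{Proof:} For $j\ge1$ let $I_j=[2^{-j},2^{1-j}]$. Divide $I_j$ into an odd number of intervals of equal length
$\lambda_j\sim2^{-jn/(\alpha\gamma)}$, which is possible since $\alpha\gamma\le n$. Define a continuous function $z$ on $\R$ as follows.
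Outside $(0,1]$ it is the identity. On $I_j$ it fixes the endpoints and maps each of the small intervals affinely onto $I_j$, with alternating orientation.
Then $z$ preserves Lebesgue measure. Set
\[ g(s)=\sgn(z(s))\,|z(s)|^{n/\gamma},\qquad \phi(\xi)=\sum_{i=1}^n\int_0^{\xi_i}g(s)\,ds. \]
For $s,s'\in I_j$,
\[ |g(s)-g(s')|\les2^{-jn/\gamma}\min\Bigl(1,\frac{|s-s'|}{\lambda_j}\Bigr)\les|s-s'|^\alpha. \]
At the endpoints of the $I_j$, and outside $(0,1]$, the function $g$ agrees with $\sgn(s)|s|^{n/\gamma}$, which is Lipschitz on $(-2,2)$. This
proves~\eqref{eq:H1}. Since $z$ preserves measure,
\[ |\{s\:|\:|g(s)-v|\le\rho\}|\les\rho^{\gamma/n}\text{\ \ for all\ \ }v\in\R,\;\rho>0, \]
and~\eqref{eq:H2} follows by taking products.

The function $g$ has the same mean value on each of the small intervals in $I_j$. On the cube $I_j^n$, therefore, $\phi$ differs from an affine function
by at most
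\[ \eps\sim2^{-jn/\gamma}\lambda_j\sim2^{-jn/\sigma}. \]
Now apply~\eqref{eq:knapp} with $V=2^{-jn}$ and let $j\to\infty$. \eproof

\end{document}
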